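# Non-ergodic pseudo-Anosov maps on compact character varieties in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed oriented surface of genus at least two and every non-abelian compact connected Lie group $G$, we construct pseudo-Anosov mapping classes that act non-ergodically on the identity component of the $G$-character variety. They exist in every coset of every infinite normal subgroup of the mapping class group. The proof applies KAM theory to a blow-up of the trivial representation. In contrast, we show that for semisimple $G$ every infinite normal subgroup acts ergodically.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$ and mapping class group $\mathrm{Mod}$. For a compact connected Lie group $G$, let $X(G)$ be the component of the trivial representation in $\mathrm{Hom}(\pi,G)/G$. If $G$ is simply connected, for instance $G=\mathrm{SU}(n)$, this is the whole character variety. Goldman's symplectic form $\omega$ [G84] defines a $\mathrm{Mod}$-invariant probability measure $\nu$ on $X(G)$. The action of $\mathrm{Mod}$ is ergodic, by Goldman [G97] and Pickrell–Xia [PX].

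### Previous results

*Single elements.* Brown [Br] and Forni–Goldman–Lawton–Matheus [FGLM] used KAM theory to prove non-ergodicity of pseudo-Anosov classes on certain relative $\mathrm{SU}(2)$ and $\mathrm{SU}(3)$ character varieties of the once-punctured torus. Goldman [G06, Problem 2.8] asked for a pseudo-Anosov class of a *closed* surface that is not ergodic on the $\mathrm{SU}(2)$-character variety. Using explicit invariant rational functions, Saadi found $\mathrm{SU}(2)$ examples on the non-orientable surface $N_4$ [S1] and on the orientable surface of genus two [S2]. To our knowledge, the problem was open for every $g\ge3$, and in every genus $g\ge 2$ for simple groups of higher rank.

*Normal subgroups.* Funar–Marché [FuM] proved ergodicity of the first Johnson subgroup for $\mathrm{SU}(2)$. Bouilly [Bo] proved ergodicity of the Torelli group for semisimple $G$, and asked about the rest of the Johnson filtration [Bo, Question 1]. For $\mathrm{SU}(2)$ and any non-central normal subgroup, Marché–Wolff [MW] proved the weaker property that almost every orbit is dense.

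### New results

**Theorem A.** *Let $g\ge2$ and let $G$ be a non-abelian compact connected Lie group. Let $N$ be an infinite normal subgroup of $\mathrm{Mod}$, and let $\psi\in\mathrm{Mod}$. Then the coset $N\psi$ contains infinitely many pseudo-Anosov classes that are not ergodic on $(X(G),\nu)$.*

*If $G$ is simple and simply connected, each of them can be chosen to have an elliptic fixed point in the smooth locus, every neighbourhood of which contains a positive-measure union of invariant Lagrangian tori.*

This solves Goldman's problem in every genus and for every non-abelian $G$. The examples can be taken arbitrarily deep in the Johnson filtration. They can also be given any prescribed symplectic action on $H_1(\Sigma;\mathbb Z)$, so they can be Anosov on the $\mathrm U(1)$-character variety.

**Theorem B.** *Let $g\ge2$ and let $G$ be compact, connected and semisimple. Every infinite normal subgroup of $\mathrm{Mod}$ acts ergodically on $(X(G),\nu)$, and the action is weakly mixing.*

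This strengthens the theorem of Marché–Wolff and answers Bouilly's question on $X(G)$. When $G$ is not simply connected, we make no claim about the other components of $\mathrm{Hom}(\pi,G)/G$.

### Method

From [Br, FGLM] we take the idea of blowing up a point fixed by the whole mapping class group and applying KAM theory nearby. We blow up the trivial representation, where Funar and Marché also expanded trace functions. The Birkhoff invariants, which [FGLM] evaluate by computer for $\mathrm{SU}(3)$, are here *prescribed*.

After rescaling, Torelli elements are close to the identity, and their high powers approximate symplectic flows. This mechanism is familiar from non-discrete pseudo-groups; see [LR]. We prove that these flows realize every finite symplectic jet, in particular that of a non-degenerate elliptic point.

## 2. Reductions and standard facts

**The group $G$.** A finite cover of $G$ is a product of a torus and simple, simply connected groups $G_i$. The product of their character varieties maps equivariantly onto $X(G)$, and this map is the quotient by a finite measure-preserving group. If a mapping class has invariant sets of arbitrarily small positive measure in one $X(G_i)$, it therefore has such sets in $X(G)$.

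So Theorem A reduces to simple, simply connected groups. Theorem B reduces to ergodicity for simply connected groups, since weak mixing is ergodicity on $X(G\times G)$. Until the last proof of Section 6, $G$ is simple and simply connected, and $X=X(G)$. The measure $\nu$ is carried by the analytic symplectic manifold $X^*\subset X$ of classes whose stabilizer is the centre of $G$.

**The group $N$.** An infinite normal subgroup contains a pseudo-Anosov class [Iv]. Its commutator with a separating Dehn twist is a non-trivial element of the Torelli group $\mathcal I$, which is torsion-free [FM]. Replacing $N$ by $N\cap\mathcal I$, *we assume from now on that $N\subset\mathcal I$.*

Since $\mathrm{Mod}$ is residually finite [FM], a coset of $N$ splits into arbitrarily many cosets of a smaller infinite normal subgroup. For Theorem A it thus suffices to find one example in each coset.

We use two further facts.

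**(Z)** *A conjugation-invariant regular function on $\mathrm{Hom}(\pi,G_{\mathbb C})$ that vanishes on a subset of $X$ of positive measure is identically zero.*

Indeed, by analyticity it vanishes on an open subset of $X^*$. The corresponding representations form a maximal totally real submanifold of the smooth locus of $\mathrm{Hom}(\pi,G_{\mathbb C})$, and this variety is irreducible [Li].

**(KAM)** [Ar, Appendix 8]. *Let an analytic symplectic map in dimension $2d$ have a fixed point with eigenvalues $e^{\pm i\beta_1},\dots,e^{\pm i\beta_d}$. Suppose that $k\cdot\beta\notin2\pi\mathbb Z$ for all $k\in\mathbb Z^d$ with $0<\sum|k_j|\le4$. Suppose also that the matrix $(b_{jl})$ in the Birkhoff normal form*
$$z_j\longmapsto z_j\exp i\Big(\beta_j+\sum_l b_{jl}|z_l|^2\Big)+O(|z|^4)$$
*is invertible. Then every neighbourhood of the fixed point contains a positive-measure union of invariant Lagrangian tori.*

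We call such a fixed point a *twist point*. Twist points persist under $C^\infty$-small symplectic perturbations. The fixed point persists, its simple eigenvalues stay on the unit circle, and $(b_{jl})$ depends continuously on the 3-jet.

## 3. Hamiltonians on the tangent cone

Fix an invariant inner product on the Lie algebra $\mathfrak g$ of $G$. Let $a_i,b_i$ be standard generators of $\pi$. We use the same letters for the resulting symplectic basis of $H=H_1(\Sigma;\mathbb R)$, and write $u\cdot v$ for the intersection form.

Put $V=\mathrm{Hom}(H,\mathfrak g)$. For $x\in V$ write $x_i=x(a_i)$ and $y_i=x(b_i)$. The space $V$ is symplectic, with Poisson bracket
$$\{\langle x(u),v\rangle,\langle x(u'),v'\rangle\}=(u\cdot u')\langle v,v'\rangle .$$
The action of $G$ has moment map $\mu(x)=\sum_i[x_i,y_i]$.

Let $V^\circ$ be the open set of $x$ whose image generates $\mathfrak g$. On $V^\circ$ the stabilizers equal the centre of $G$, and $\mu$ is a submersion. Hence
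$$M_0=(\mu^{-1}(0)\cap V^\circ)/G$$
is an analytic symplectic manifold, on which $\mathrm{Sp}(H)$ acts. Brackets of $G$-invariant functions can be computed on $V$.

Let $\mathfrak a$ be the real Lie algebra generated, under the Poisson bracket, by the quartics
$$h_{u,v}(x)=\big|[x(u),x(v)]\big|^2\qquad(u,v\in H).$$

**Proposition 3.1.** *There is a point $p\in M_0$ such that, at each point of the orbit $\mathrm{Sp}(H)p$, every finite jet of a function on $M_0$ is the jet of an element of $\mathfrak a+\mathbb R$.*

Fix a Cartan subalgebra $\mathfrak t$ and write $\mathfrak g=\mathfrak t\oplus\bigoplus_{\alpha>0}\mathfrak g_\alpha$. Each $\mathfrak g_\alpha$ is a real plane with a quarter-turn $J$, and $v\in\mathfrak t$ acts on it as $\alpha(v)J$. A subscript $\alpha$ denotes the component in $\mathfrak g_\alpha$. Identifying $\mathfrak t^*$ with $\mathfrak t$, the $\mathfrak t$-component of $[v,w]$ is $\sum_\alpha\langle Jv_\alpha,w_\alpha\rangle\alpha$. For $u\in H$ put
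$$A_u=-(\operatorname{ad}x(u))^2 .$$
Recall that the gradients of the invariant polynomials at a regular semisimple element span its centralizer.

**Lemma 3.2.** *There is $p=(x_i,y_i)\in\mu^{-1}(0)\cap V^\circ$ with the following properties. The vector $x_1$ lies in $\mathfrak t$, the numbers $\alpha(x_1)^2$ are non-zero and distinct, and every $(x_2)_\alpha$ is non-zero. Moreover $T_p^*M_0$ is spanned by the differentials of the functions*

*(i) $P(x(u))$, for $u\in H$ and $P$ an invariant polynomial on $\mathfrak g$;*

*(ii) $\langle x(a),A_{a_1}^kx(a)\rangle$, for $k\ge1$ and $a\in H'=\operatorname{span}(a_i,b_i:i\ge2)$.*

*Proof.* **Step 1: choice of $x_1,x_2$.** Let $\mathcal D$ be the space of operators $\Theta$ on $\mathfrak g$ that vanish on $\mathfrak t$ and act on each $\mathfrak g_\alpha$ as $\theta_\alpha J$, where $\theta_\alpha\in\mathbb R$ and $\theta_\alpha=0$ for simple $\alpha$. We claim that generic $(x_1,x_2)\in\mathfrak t\times\mathfrak g$ satisfy
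$$\Theta\in\mathcal D,\quad dP_{x_1+sx_2}(\Theta x_2)=0\ \text{ for all }P,s\qquad\Longrightarrow\qquad\Theta=0. \tag{1}$$
This is a Zariski-open rank condition, so it suffices to verify its complexification at one complex point.

Take a principal $\mathfrak{sl}_2$-triple $(e_+,h_0,e_-)$, with $h_0\in\mathfrak t_{\mathbb C}$ and $e_-$ a sum of root vectors for the negative simple roots. Let $n$ be a sum of non-zero root vectors, one for each positive root. Since $\Theta e_-=0$, the equations at $(h_0,e_-+\eta n)$ with $\eta\ne0$ are
$$dP_{h_0+s(e_-+\eta n)}(\Theta n)=0 .$$
It suffices to show that this last system has only the zero solution at $\eta=0$, since the same then holds for small $\eta$.

The element $h_0+se_-=\exp(\frac s2\operatorname{ad}e_-)h_0$ has centralizer $\exp(\frac s2\operatorname{ad}e_-)\mathfrak t_{\mathbb C}$. So $\Theta n$ is orthogonal to $(\operatorname{ad}e_-)^k\mathfrak t_{\mathbb C}$ for every $k\ge1$. By $\mathfrak{sl}_2$-theory, that space is the sum of the root spaces of height $-k$. Since $\Theta n$ lies in the sum of the positive root spaces, $\Theta n=0$, and so $\Theta=0$.

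Fix $x_1,x_2$ satisfying (1) and the genericity conditions in the statement. They generate $\mathfrak g$, because the subalgebra they generate contains every $\mathfrak g_\alpha$.

**Step 2: the other coordinates.** There are three cases.

- If $g\ge3$, take $x_3=\sum_\alpha J(x_2)_\alpha$, with $x_i=0$ for $i>3$ and $y_i=0$ for $i\ge2$.
- If $g=2$ and $\operatorname{rank}G\ge2$, choose a relation $\sum_{\alpha>0}c_\alpha\alpha=0$ with all $c_\alpha\ne0$. One is obtained by expanding the sum of the non-simple positive roots in simple roots. Take $y_2=\sum_\alpha c_\alpha J(x_2)_\alpha/|(x_2)_\alpha|^2$.
- If $g=2$ and $G=\mathrm{SU}(2)$, take $y_2=0$.

In each case $\sum_{i\ge2}[x_i,y_i]\perp\mathfrak t$, so we can solve $\mu=0$ for $y_1\in\mathfrak t^\perp$. This defines $p$. In the first two cases, $a\mapsto x(a)_\alpha$ maps $H'$ onto $\mathfrak g_\alpha$ for every $\alpha$.

**Step 3: spanning.** Let $\xi\in\ker d\mu_p\subset V$ be annihilated by the differentials of (i) and (ii). We must show that $\xi$ is tangent to the $G$-orbit of $p$.

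By (i), $\xi(a_1)\in\mathfrak t^\perp=[\mathfrak g,x_1]$. Subtracting a vector tangent to the orbit, we may assume $\xi(a_1)=0$. Apply (i) with $u=a_1+sw$ and divide by $s$. This gives
$$dP_{x_1+sx(w)}(\xi(w))=0\qquad(w\in H,\ s\in\mathbb R). \tag{2}$$
At $s=0$ we get $\xi(H)\perp\mathfrak t$.

By (ii), $\sum_\alpha\alpha(x_1)^{2k}\langle x(a)_\alpha,\xi(a)_\alpha\rangle=0$ for all $k\ge1$. The Vandermonde determinant then gives
$$\langle x(a)_\alpha,\xi(a)_\alpha\rangle=0\qquad(a\in H',\ \alpha>0). \tag{3}$$

We deduce that $\xi(a)_\alpha=\theta_\alpha Jx(a)_\alpha$ on $H'$, for some constants $\theta_\alpha$. In the first two cases, (3) reads $L_1K_1+L_2K_2=0$ for linear forms on $H'$ with $L_1,L_2$ independent. This forces $(K_1,K_2)=\theta_\alpha(-L_2,L_1)$. In the third case, (3) makes $\xi(a_2)$ and $\xi(b_2)$ orthogonal to $(x_2)_\alpha$. The $\mathfrak t$-component of $d\mu_p(\xi)=0$ makes $\xi(b_2)$ orthogonal to $J(x_2)_\alpha$ as well. Thus $\xi(b_2)=0$, and the same conclusion holds.

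Subtracting $[v,p]$ for a suitable $v\in\mathfrak t$, we arrange that $\theta_\alpha=0$ for simple $\alpha$, while keeping $\xi(a_1)=0$. Now (2) with $w=a_2$, together with (1), gives $\xi|_{H'}=0$. Finally, $d\mu_p(\xi)=[x_1,\xi(b_1)]=0$ and $\xi(b_1)\perp\mathfrak t$, so $\xi(b_1)=0$. ∎

*Proof of Proposition 3.1.* Take $p$ from Lemma 3.2. Since $\mathfrak a$ is $\mathrm{Sp}(H)$-invariant, it suffices to work at $p$.

Let $\mathcal O$ be the ring of formal power series on $M_0$ at $p$, with maximal ideal $\mathfrak m$. Let $\mathcal L$ be the $\mathfrak m$-adic closure of $\mathfrak a+\mathbb R$ in $\mathcal O$; it is a Lie algebra. Let $\mathcal L_j\subset S^jT_p^*$ be the image of $\mathcal L\cap\mathfrak m^j$ in $\mathfrak m^j/\mathfrak m^{j+1}$. For the constant Poisson bracket on $T_pM_0$ we have $\{\mathcal L_2,\mathcal L_j\}\subset\mathcal L_j$. We must show that $\mathcal L_j=S^jT_p^*$ for all $j\ge1$.

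**Step 1: powers of covectors.** Suppose $a\cdot b=1$ and $u\cdot a=u\cdot b=0$. Put $Q_k=\langle x(a),A_u^kx(a)\rangle$. Then $Q_1=h_{u,a}$, and $\langle x(a),A_ux(b)\rangle\in\mathfrak a$ by polarization. The components of $x(u)$ Poisson commute with those of $x(u)$, $x(a)$ and $x(b)$. Therefore
$$\{Q_k,\langle x(a),A_ux(b)\rangle\}=2Q_{k+1},$$
and $Q_k\in\mathfrak a$ for all $k\ge1$. Polarizing again, we get in particular
$$\langle x(a),A_{a_1}^kx(a')\rangle\in\mathfrak a\qquad(a,a'\in H',\ k\ge1). \tag{4}$$

Let $u$ range over a small ball $U\subset H$ around $a_1$, and choose $a,b$ as above close to $a_2,b_2$. Near the first coordinate $x_1$ of $p$, the function $\alpha^2$ on $\mathfrak t$ extends to an invariant analytic function $\lambda_\alpha$ on $\mathfrak g$. Near $p$, the non-zero eigenvalues of $A_u$ are the distinct numbers $\lambda_{\alpha,u}=\lambda_\alpha(x(u))$. Hence
$$Q_k=\sum_\alpha q_{\alpha,u}\,\lambda_{\alpha,u}^k ,$$
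where $q_{\alpha,u}$ is the squared length of the projection of $x(a)$ to the corresponding eigenspace. The function $q_{\alpha,u}$ is analytic, and $q_{\alpha,u}(p)>0$.

So $\sum_\alpha q_{\alpha,u}\Lambda(\lambda_{\alpha,u})\in\mathfrak a$ for every polynomial $\Lambda$ with $\Lambda(0)=0$. We can prescribe the jets of $\Lambda$, to any order, at the distinct non-zero points $\lambda_{\alpha,u}(p)$. It follows that
$$q_{\alpha,u}\big(\lambda_{\alpha,u}-\lambda_{\alpha,u}(p)\big)^j\in\mathcal L\qquad(j\ge1). \tag{5}$$
Put $\ell_{\alpha,u}=d\lambda_{\alpha,u}(p)$. By (5), $\ell_{\alpha,u}^j\in\mathcal L_j$ for all $j\ge1$.

**Step 2: a common subspace.** For a covector $\ell$ with $\ell^2\in\mathcal L_2$, put
$$E_\ell=\{m\in T_p^*:\ell m\in\mathcal L_2\}.$$
Suppose also that $\ell'^2\in\mathcal L_2$ and $\{\ell,\ell'\}\ne0$. Bracketing the two squares gives $\ell\ell'\in\mathcal L_2$. The identity
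$$\{\ell'^2,\ell m\}=2\{\ell',\ell\}\,\ell'm+2\{\ell',m\}\,\ell\ell'$$
then gives $E_\ell\subset E_{\ell'}$. By symmetry, $E_\ell=E_{\ell'}$.

Now
$$\{\ell_{\alpha,u},\ell_{\beta,v}\}=(u\cdot v)\,\big\langle\nabla\lambda_\alpha(x(u)),\nabla\lambda_\beta(x(v))\big\rangle ,$$
evaluated at $p$, and $\nabla\lambda_\alpha(x_1)=2\alpha(x_1)\alpha$. If $U$ is small, this bracket is non-zero whenever $u\cdot v\ne0$ and $\langle\alpha,\beta\rangle\ne0$. These two conditions define a graph on the pairs $(\alpha,u)$. The graph is connected, because the root system is irreducible and any two vectors of $U$ pair non-trivially with a common third one.

So all the spaces $E_{\ell_{\alpha,u}}$ equal one subspace $E$, which contains every $\ell_{\alpha,u}$.

**Step 3: $E=T_p^*$.** Near $x_1$, every invariant polynomial is an analytic function of the $\lambda_\alpha$. So $E$ contains the differential of $P(x(u))$ for $u\in U$. This differential is polynomial in $u$, so it lies in $E$ for all $u\in H$.

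Next, abbreviate $q=q_{\alpha,u}$, $\ell=\ell_{\alpha,u}$ and $w=\lambda_{\alpha,u}-\lambda_{\alpha,u}(p)$. For $h\in\mathfrak a$, (5) shows that $\mathcal L$ contains
$$\{qw^2,h\}-2\{w,h\}(p)\,qw=\{q,h\}w^2+2qw\big(\{w,h\}-\{w,h\}(p)\big).$$
This series lies in $\mathfrak m^2$, with quadratic part $\{q,h\}(p)\,\ell^2+2q(p)\,\ell\; d\{w,h\}(p)$. Hence $d\{\lambda_{\alpha,u},h\}(p)\in E$.

Since $\mathfrak g$ is simple, $\sum_\alpha\lambda_{\alpha,u}$ is a fixed positive multiple of $|x(u)|^2$. So $d\{|x(u)|^2,h\}(p)\in E$ for $u\in U$, and then for all $u\in H$ by polynomiality.

Given $0\ne a\in H'$, choose $b\in H'$ with $a\cdot b=1$. Take $u=a$ and $h=\langle x(a),A_{a_1}^kx(b)\rangle$, which is allowed by (4). The bracket is $2\langle x(a),A_{a_1}^kx(a)\rangle$. Thus $E$ contains the differentials of both families in Lemma 3.2, and $E=T_p^*$.

**Step 4: conclusion.** Choose $\ell,\ell'$ among the $\ell_{\alpha,u}$ with $\{\ell,\ell'\}\ne0$. For any covectors $m,m'$,
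$$\{\ell m,\ell'm'\}\equiv\{\ell,\ell'\}\,mm'\pmod{\ell\,T_p^*+\ell'\,T_p^*}.$$
By Step 3, $\mathcal L_2=S^2T_p^*$, which is the full symplectic Lie algebra. Each $S^jT_p^*$ is an irreducible module over this algebra, and $\mathcal L_j$ is a submodule containing $\ell^j\ne0$. Hence $\mathcal L_j=S^jT_p^*$. ∎

From now on, $M$ is the connected component of $p$ in $M_0$. The connected group $\mathrm{Sp}(H)$ preserves it.

## 4. Blowing up the trivial representation

### 4.1 The rescaled family

Let $(\varepsilon,x)\in\mathbb R\times V^\circ$, with $|\varepsilon|\,\|x\|$ small. Define a representation $\rho_{\varepsilon,x}$ of the free group on the $a_i,b_i$ by
$$a_i\mapsto\exp(\varepsilon x_i),\qquad b_i\mapsto\exp(\varepsilon y_i).$$
For each word $w$, the function $\log\rho_{\varepsilon,x}(w)$ is analytic near $\varepsilon=0$ and equals $\varepsilon x([w])+O(\varepsilon^2)$. By the Baker–Campbell–Hausdorff formula,
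$$\mu_\varepsilon(x)=\varepsilon^{-2}\log\rho_{\varepsilon,x}\Big(\prod_i[a_i,b_i]\Big)$$
extends analytically to $\varepsilon=0$, with $\mu_0=\mu$.

Consequently $\mathcal M=\{(\varepsilon,x):\mu_\varepsilon(x)=0\}/G$ is an analytic manifold near $\varepsilon=0$, on which $\varepsilon$ is a submersion. Its fibre over $0$ is $M_0$. For $\varepsilon\ne0$, the map $x\mapsto[\rho_{\varepsilon,x}]$ identifies the fibre $M_\varepsilon$ with an open subset of $X^*$.

The forms $\varepsilon^{-2}\omega$ on the fibres extend analytically to $\varepsilon=0$, where they give the symplectic form of $M_0$. To see this, represent the fundamental class by a bar cycle $\sum n_i[\gamma_i|\gamma_i']$. On cocycles $c,c'$, Goldman's form is
$$\omega(c,c')=\sum_i n_i\big\langle c(\gamma_i),\operatorname{Ad}\rho(\gamma_i)\,c'(\gamma_i')\big\rangle .$$
A tangent vector $\xi$ at $x$ gives the cocycle $c(\gamma)=\varepsilon\xi([\gamma])+O(\varepsilon^2)$, which is analytic in $(\varepsilon,x)$. So $\varepsilon^{-2}\omega$ is analytic, and at $\varepsilon=0$ it is the untwisted cup product on $V=H^1(\Sigma;\mathfrak g)$.

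By Darboux's theorem with a parameter, each point of $M$ has a neighbourhood in $\mathcal M$ with analytic coordinates $(\varepsilon,z)$, $z\in\mathbb R^{2d}$, in which $\varepsilon^{-2}\omega$ is the standard form in $z$. We call these *adapted charts*.

Represent $\varphi\in\mathrm{Mod}$ by an automorphism of the free group fixing $\prod[a_i,b_i]$. The action $\rho\mapsto\rho\circ\varphi^{-1}$ becomes
$$x_i\mapsto\varepsilon^{-1}\log\rho_{\varepsilon,x}(\varphi^{-1}a_i),\qquad y_i\mapsto\varepsilon^{-1}\log\rho_{\varepsilon,x}(\varphi^{-1}b_i).$$
So $\varphi$ acts analytically on a neighbourhood of $M_0$ in $\mathcal M$, preserving $\varepsilon$. On $M_0$ it acts through its image $\varphi_*\in\mathrm{Sp}(H)$.

### 4.2 Leading vector fields

For $k\ge1$, let $\mathcal I_k$ be the group of mapping classes $f$ that, in adapted charts along $M$, have the form
$$z\longmapsto z+\varepsilon^kY_f^k(z)+O(\varepsilon^{k+1}).$$
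Then $\mathcal I\subset\mathcal I_1$. The coefficient $Y^k_f$ is a well-defined analytic symplectic vector field on $M$, and it is additive in $f$. Conjugating $f$ by $\varphi$ pushes this field forward by $\varphi_*$. If $f\in\mathcal I_k$ and $f'\in\mathcal I_l$, Taylor expansion gives
$$[f,f']\in\mathcal I_{k+l},\qquad Y^{k+l}_{[f,f']}=\pm[Y_f^k,Y_{f'}^l]. \tag{6}$$
Let $\mathfrak n$ be the real span of all $Y_f^k$ with $k\ge1$ and $f\in N\cap\mathcal I_k$.

**Proposition 4.1.** *At each $q\in\mathrm{Sp}(H)p$, every finite jet of a symplectic vector field is the jet of an element of $\mathfrak n$.*

*Proof.* First we show that $\mathfrak n\ne0$. Take $1\ne f\in N$, and suppose that $f\in\mathcal I_k$ for all $k$. By analyticity, $f$ fixes a non-empty open subset of $X^*$ pointwise. By (Z),
$$\operatorname{tr}\operatorname{Ad}\rho(\gamma)=\operatorname{tr}\operatorname{Ad}\rho(f^{-1}\gamma)\qquad\text{for all }\gamma\in\pi,\ \rho\in\mathrm{Hom}(\pi,G_{\mathbb C}).$$
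Apply this to a Fuchsian representation, lifted to $\mathrm{SL}_2(\mathbb R)$ and composed with the principal homomorphism $\mathrm{SL}_2(\mathbb C)\to G_{\mathbb C}$. The trace is then a strictly increasing function of the hyperbolic length of $\gamma$. So $f$ acts trivially on Teichmüller space and has finite order, which is impossible in $\mathcal I$.

Thus there is a largest $k$ with $f\in\mathcal I_k$, and $Y_f^k\ne0$. As $M$ is connected, this field has non-zero Taylor series at every point.

Next, consider the Dehn twist about the separating curve $c=[a_1,b_1]$. It conjugates $a_1,b_1$ by $c^{\pm1}$ and fixes the other generators. Since $\log\rho_{\varepsilon,x}(c)=\varepsilon^2[x_1,y_1]+O(\varepsilon^3)$, it lies in $\mathcal I_2$. Up to sign, its leading field is induced by
$$\dot x_1=[[x_1,y_1],x_1],\qquad \dot y_1=[[x_1,y_1],y_1].$$
This is the Hamiltonian field of $\frac12h_{a_1,b_1}$.

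The conjugates of this twist give the $\mathrm{Sp}(2g,\mathbb Z)$-orbit of that quartic. By Zariski density, the span of the orbit is $\mathrm{Sp}(H)$-invariant. It therefore contains $h_{u,v}$ when $u\cdot v=1$, and then for all $u,v$ by scaling and continuity. Since $N$ is normal, (6) and the Jacobi identity show that $\mathfrak n$ is stable under brackets with the Hamiltonian fields of $\mathfrak a$.

Let $\mathcal O$ be the ring of formal series at $q$, with maximal ideal $\mathfrak m$. Let $\mathcal H\subset\mathcal O$ be the closure of the space of all local Hamiltonians of fields in $\mathfrak n$. It contains the constants and a non-constant series. By Proposition 3.1, $\{\mathcal O,\mathcal H\}\subset\mathcal H$.

Brackets with Darboux coordinates are partial derivatives, so $\mathcal H$ contains a series $h$ with $dh(q)\ne0$. For every $j$, the map $\{h,\cdot\}$ sends $\mathfrak m^{j+1}$ onto $\mathfrak m^j/\mathfrak m^{j+1}$. Hence $\mathcal H=\mathcal O$. ∎

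### 4.3 Every symplectic jet is a limit

**Proposition 4.2.** *Fix an adapted chart centred at $p$. Let $\psi\in\mathrm{Mod}$ and $r\ge1$, and let $\Psi$ be a germ of symplectomorphism of $(\mathbb R^{2d},0)$. There are classes $\varphi_\varepsilon\in N\psi$, for small $\varepsilon>0$, with the following property. In the coordinate $z$ on $M_\varepsilon$, the map $\varphi_\varepsilon$ is defined on a ball about $0$ independent of $\varepsilon$. As $\varepsilon\to0$, it converges there in $C^\infty$ to a map with the same $r$-jet at $0$ as $\Psi$.*

*Proof.* Call a germ $\Phi:(M,q)\to(M,q')$ *attainable* if there are $n_\varepsilon\in N$ whose actions on $M_\varepsilon$, read in adapted charts at $q$ and $q'$, are defined on a fixed ball and converge there to $\Phi$ in $C^\infty$. This does not depend on the charts. Attainable germs are symplectic, and compositions of attainable germs are attainable.

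*Flows of fields in $\mathfrak n$ are attainable.* Write $Y=\sum_ic_iY^{k_i}_{f_i}$ with $f_i\in N\cap\mathcal I_{k_i}$, and set
$$s_\varepsilon=\prod_if_i^{\lfloor c_i\varepsilon^{1/2-k_i}\rfloor}\in N .$$
For fixed $f\in\mathcal I_k$ and $|m|\varepsilon^k$ small, we have
$$f^m(z)=z+m\varepsilon^kY_f^k(z)+O\big(|m|\varepsilon^{k+1}+m^2\varepsilon^{2k}\big)$$
on compact subsets of a chart, in every $C^l$ norm in $z$. Therefore
$$s_\varepsilon(z)=z+\varepsilon^{1/2}Y(z)+O(\varepsilon)$$
in every such norm. This is an Euler scheme for $Y$ with step $\varepsilon^{1/2}$. For small $|t|$, the iterates $s_\varepsilon^{\lfloor t\varepsilon^{-1/2}\rfloor}$ converge with all derivatives, on a smaller ball, to the time-$t$ flow of $Y$. Subdividing a trajectory gives the claim for every time at which the flow is defined.

*Returning to $p$.* Call two points of $M$ equivalent if a finite composition of flows of $\mathfrak n$ carries one to the other. By Proposition 4.1, $\mathfrak n$ spans the tangent space at each point of $\mathrm{Sp}(H)p$. So the class of such a point contains a neighbourhood of it. The orbit $\mathrm{Sp}(H)p$ is connected, so it lies in one class. Hence there is an attainable germ $\Phi_1$ with $\Phi_1(\psi_*p)=p$.

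*Correcting the jet.* The $r$-jets of symplectic germs fixing $p$ form a connected Lie group. Its Lie algebra consists of the $r$-jets of symplectic vector fields vanishing at $p$. By Proposition 4.1, all of these come from $\mathfrak n$. Every element of the group is a finite product of exponentials, so it is the jet of an attainable germ.

Choose an attainable germ $\Phi_2$ fixing $p$ such that $\Phi_2\Phi_1\psi_*$ has the $r$-jet of $\Psi$. If $n_\varepsilon\in N$ converges to $\Phi_2\Phi_1$ in the above sense, take $\varphi_\varepsilon=n_\varepsilon\psi$. ∎

## 5. Proof of Theorem A

We make the classes pseudo-Anosov by a correction taken from a fixed finite set. The following lemma is a standard hyperbolic analogue of a lemma of Abels–Margulis–Soifer [AMS].

**Lemma 5.1.** *There is a finite set $\mathcal S\subset N$ such that, for every $\varphi\in\mathrm{Mod}$, some element of $\varphi\mathcal S$ is pseudo-Anosov.*

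*Proof.* The curve graph is hyperbolic, and the mapping classes acting loxodromically on it are exactly the pseudo-Anosov ones [MM]. Choose $\delta$ so that Gromov products satisfy
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta .$$
An isometry $\gamma$ is loxodromic if $d(w,\gamma w)>2(\gamma w|\gamma^{-1}w)_w+2\delta$ for some $w$ [CDP, Chapter 9].

The group $N$ contains a pseudo-Anosov class and all its conjugates. So it contains four loxodromic elements with pairwise disjoint pairs of endpoints. Fix a vertex $o$. Taking high powers, we obtain $f_1,\dots,f_4\in N$ and constants $C$ and $L>3C+7\delta$ such that
$$d(o,f_io)\ge L,\qquad(f_io|f_jo)_o\le C,\qquad(f_i^{-1}o|f_j^{-1}o)_o\le C\qquad(i\ne j).$$
Let $\mathcal S=\{f_if_j^{-1}:i\ne j\}$.

For any point $y$, at most one index $i$ has $(y|f_io)_o>C+\delta$. So, given $\varphi$, each of the inequalities
$$(f_jo|\varphi f_io)_o\le C+\delta,\qquad(f_jo|\varphi f_io)_{\varphi o}\le C+\delta$$
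fails for at most four of the twelve pairs $i\ne j$. Choose a pair for which both hold.

Put $\gamma=\varphi f_if_j^{-1}$, $w=f_jo$ and $o'=\gamma^{-1}\varphi o=f_jf_i^{-1}o$. The two inequalities give
$$(o|\gamma w)_w\ge L-C-\delta,\qquad(o'|\gamma^{-1}w)_w\ge L-C-\delta .$$
On the other hand, $(o|o')_w=(f_j^{-1}o|f_i^{-1}o)_o\le C$. Applying hyperbolicity twice, we get $(\gamma w|\gamma^{-1}w)_w\le C+2\delta$. Also $d(w,\gamma w)\ge L-C-\delta>2C+6\delta$. So $\gamma$ is loxodromic. ∎

*Proof of Theorem A.* Choose $\beta_1,\dots,\beta_d$ so that $\beta_1,\dots,\beta_d,2\pi$ are rationally independent. The symplectic map of $\mathbb C^d$ given by
$$\Psi(z)_j=z_j\exp i\big(\beta_j+|z_j|^2\big)$$
has a twist point at $0$. Apply Proposition 4.2 with $r=3$. The resulting classes $\varphi_\varepsilon\in N\psi$ converge in the chart to a map with a twist point at $0$.

By Lemma 5.1, choose $f_\varepsilon\in\mathcal S$ so that $\varphi_\varepsilon f_\varepsilon$ is pseudo-Anosov. It lies in $N\psi$ because $N$ is normal. Each of the finitely many elements of $\mathcal S\subset\mathcal I$ converges to the identity in the chart as $\varepsilon\to0$. So $\varphi_\varepsilon f_\varepsilon$ has the same limit as $\varphi_\varepsilon$.

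Fix a sufficiently small $\varepsilon>0$. By persistence, the analytic symplectic map $\varphi_\varepsilon f_\varepsilon$ of $X^*$ has a twist point. By (KAM), every neighbourhood of that point contains a positive-measure union of invariant Lagrangian tori. These unions are invariant sets of arbitrarily small positive measure. With the reductions of Section 2, this proves Theorem A. ∎

## 6. Proof of Theorem B

As in [Bo, MW], we compare the powers of a Dehn twist with those of a conjugate by an element of $N$. We make the comparison in $L^2$. The blow-up supplies the required independence of rotation numbers.

Let $T=\exp\mathfrak t$, with Weyl group $W$. By (Z), $\rho(a_1)$ is regular for almost every $[\rho]$. We can then write $\rho(a_1)=k\,t(\rho)\,k^{-1}$, with $t(\rho)$ in the exponential of the open fundamental alcove. The element $t(\rho)$ is unique, and $k$ is unique modulo $T$.

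Let $\tau\in T$ act by replacing $\rho(b_1)$ with $\rho(b_1)k\tau k^{-1}$ and keeping the other generators. This action is generated by Goldman's Hamiltonian twist flows [G86], and it preserves $\nu$ and $t$. The Dehn twist $D$ about $a_1$, taken in the appropriate direction, acts by
$$D[\rho]=t(\rho)\cdot[\rho]. \tag{7}$$

**Lemma 6.1.** *For every non-trivial character $\chi$ of $T$ there is $f\in N$ such that, for every character $\chi'$ and every $c\in\mathbb C$, the set where $\chi(t)=c\,\chi'(t\circ f)$ is $\nu$-null.*

*Proof.* Near $(0,p)\in\mathcal M$, let $\vartheta\in\mathfrak t$ be the conjugate of $x_1$ in the positive Weyl chamber. It is an analytic function, and $t=\exp(\varepsilon\vartheta)$ for small $\varepsilon>0$. Its restriction to $M$ is a submersion at $p$, because in Lemma 3.2 we may vary $x_1$ in $\mathfrak t$ and solve again for $y_1$.

The group $N$ fixes $(0,p)$, so it acts on analytic germs at that point. For $\sigma\in W$, consider the germ $u_\sigma=d\chi(\sigma\vartheta)$. Its differential along $M$ at $p$ is non-zero. By Proposition 4.1, there are $k$ and $f\in N\cap\mathcal I_k$ with $(Y^k_fu_\sigma)(p)\ne0$. No non-zero power of this $f$ fixes $u_\sigma$. So the stabilizer of $u_\sigma$ has infinite index in $N$.

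A group is never a finite union of subgroups of infinite index [Ne]. We can therefore choose $f\in N$ that fixes none of the $u_\sigma$.

Suppose that for this $f$ the set in the statement has positive measure. Consider
$$\prod_{\sigma,\sigma'\in W}\big(\chi(\sigma t)-c\,\chi'(\sigma'(t\circ f))\big).$$
By $W\times W$-invariance, this is a polynomial in the fundamental characters of $G$ evaluated at $\rho(a_1)$ and $\rho(f^{-1}a_1)$. By (Z), it vanishes identically. Analytic germs form an integral domain, so for some $\sigma,\sigma'$ we have, near $(0,p)$,
$$\chi\big(\exp(\varepsilon\,\sigma\vartheta)\big)=c\,\chi'\big(\exp(\varepsilon\,\sigma'(\vartheta\circ f))\big).$$

Setting $\varepsilon=0$ gives $c=1$. Taking logarithms and dividing by $\varepsilon$ gives $d\chi(\sigma\vartheta)=d\chi'(\sigma'(\vartheta\circ f))$. On $M$ the map $f$ is the identity and $\vartheta$ is a submersion at $p$, so $d\chi\circ\sigma=d\chi'\circ\sigma'$. Hence $u_\sigma=u_\sigma\circ f$, contrary to the choice of $f$. ∎

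*Proof of Theorem B.* Now let $G=\prod G_i$ be simply connected and semisimple. The objects $X$, $\nu$, $T$ and $t$ are products over the simple factors, and (7) still holds.

Let $\chi\ne1$ be a character of $T$. Apply Lemma 6.1 to a factor on which $\chi$ is non-trivial, and use Fubini's theorem. We obtain $f\in N$ such that
$$\chi(t)\ne\chi'(t\circ f)\quad\text{almost everywhere, for every character }\chi'. \tag{8}$$
Taking $\chi'=1$ shows that every non-trivial character of $t$ differs from $1$ almost everywhere.

Decompose each $F\in L^2(X,\nu)$ under $T$ as $F=\sum_{\chi'}F_{\chi'}$. By (7), $F_{\chi'}\circ D^k=\chi'(t)^kF_{\chi'}$. Define operators of norm at most one by
$$K_nF=\frac1n\sum_{k=0}^{n-1}\chi(t)^{-k}\,(F\circ D^k),\qquad K_n'F=\frac1n\sum_{k=0}^{n-1}\chi(t)^{-k}\,(F\circ D^k\circ f).$$
On a single component they are given by
$$K_nF_{\chi'}=\frac1n\sum_{k=0}^{n-1}\Big(\frac{\chi'(t)}{\chi(t)}\Big)^kF_{\chi'},\qquad K'_nF_{\chi'}=\frac1n\sum_{k=0}^{n-1}\Big(\frac{\chi'(t\circ f)}{\chi(t)}\Big)^k(F_{\chi'}\circ f).$$
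By dominated convergence, the first expression tends to $0$ in $L^2$ unless $\chi'=\chi$. By (8), the second always tends to $0$. Finite sums of components are dense, so $K_nF\to F_\chi$ and $K_n'F\to0$ for every $F\in L^2$.

Suppose that $F$ is $N$-invariant. Since $N$ is normal, each $F\circ D^k$ is also $N$-invariant, so $K_nF=K_n'F$. Thus $F_\chi=0$. As $\chi\ne1$ was arbitrary, $F$ is $T$-invariant, and hence $D$-invariant.

The same argument applies to $F\circ\varphi$ for every $\varphi\in\mathrm{Mod}$. So $F$ is invariant under all conjugates of $D$, and these generate $\mathrm{Mod}$ [FM]. By [G97, PX], $F$ is constant. With the reductions of Section 2, this proves Theorem B. ∎
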